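\documentclass[reqno,centertags,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\jy}{\langle y\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\erf}{erf}
\DeclarePairedDelimiter{\nm}{\|}{\|}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Self-similar boundary blow-up for the IPM equation]{Self-similar blow-up at the boundary for the incompressible porous media equation in high dimensions}
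\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a smooth self-similar solution of the incompressible porous media (IPM) equation on the half-space, in every sufficiently high dimension, that becomes singular at a point of the boundary. We show that it is stable up to finitely many directions. Consequently there are smooth compactly supported data, and also rapidly decaying real-analytic data, for which the gradient of the density grows like $1/(T-t)$ and the boundary trace forms a H\"older cusp at a minimum point. This realizes, for the full equation in high dimensions, the scenario that Kiselev and Sarsam proposed and studied through a 1D model. The proof uses no computer assistance. It rests on the observation that their boundary layer closure becomes exact as the dimension tends to infinity.
\end{abstract}
\subjclass[2020]{76B03, 35Q35, 76S05, 35B44}
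\keywords{IPM equation, singularity formation, self-similar solution}
\maketitle

\section{Introduction}\label{sec_intro}

\subsection{Background and main results}

The incompressible porous media (IPM) equation describes a density $\rho$ carried by the flow that its own weight drives through a porous solid. We consider it above an impermeable floor, on $\Omega:=\R^n\times(0,\infty)$ with points $y=(x,z)$:
\begin{equation}\label{eq_IPM}
\begin{cases}
\partial_t\rho+u\cdot\grad\rho=0,\\
u=-\grad p-\rho e_z,\quad \div u=0,\quad u\cdot e_z|_{\partial\Omega}=0.
\end{cases}
\end{equation}

Local well-posedness for IPM goes back to \cite{CGO07}, and growth of derivatives over long times was shown in \cite{KY23}. Finite time blow-up from smooth data is very recent. C\'ordoba and Mart\'inez-Zoroa \cite{CM24} obtained it in 2D with a force, Alp\"oge, Buckmaster and Coiculescu \cite{ABC26} made the force smooth in space and time, and Zheng \cite{Z26} and Dai \cite{D26} removed the force on the 2D torus. These singularities are interior ones, built from infinitely many oscillatory layers, each of which is planted in the data or in the force. Blow-up is also known for solutions of infinite energy \cite{CPT25}, for Lipschitz solutions in a wedge \cite{D25}, and for the Muskat problem on the half-plane \cite{Zl24}.

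A different mechanism is expected at a boundary. Kiselev and Sarsam \cite{KS24} proposed that a boundary trace which is even, vanishes at the origin and increases away from it should steepen until it blows up, as heavy fluid slides along the floor from both sides. This is the IPM counterpart of the Hou--Luo scenario for the 3D Euler equation \cite{LH14,CH22}. They proved blow-up for a 1D model, which they derived by assuming that $\rho$ does not depend on $z$ in a layer and which is close to the C\'ordoba--C\'ordoba--Fontelos equation \cite{CCF05}. Extensions of their model appear in \cite{LZ25,Z25}. Numerically, the singularity of the full equation is self-similar \cite{W25}. To our knowledge, however, the scenario has not been established for \eqref{eq_IPM} itself in any dimension, and no asymptotically self-similar IPM singularity from smooth data of finite energy is known.

We establish the scenario for \eqref{eq_IPM} when $n$ is large. We call a function \emph{axisymmetric} if it depends only on $|x|$ and $z$. Our first result, proved in Section \ref{sec_profile}, provides an exact profile.

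\begin{theorem}\label{thm_profile}
There is $n_0$ such that for every $n\ge n_0$ there are $\gamma=\gamma_n\in(\frac12,\frac34)$, an axisymmetric function $P\in C^\infty(\overline\Omega)$ and a vector field $U\in C^\infty(\overline\Omega;\R^{n+1})$ for which
\[
\rho=L^\gamma P(y/L),\qquad u=L^\gamma U(y/L),\qquad L(t):=(1-t/T)^T,\qquad T:=\frac1{1-\gamma},
\]
solves \eqref{eq_IPM} for $t<T$. For all $y\in\overline\Omega$ and $j\ge0$,
\begin{equation}\label{eq_bounds}
P\approx_n |x|^2\jy^{\gamma-2},\qquad |\grad^jP|+|\grad^jU|\lesssim_{n,j}\jy^{\gamma-j},\qquad y\cdot(y+U)\gtrsim|y|^2 .
\end{equation}
The trace $P(x,0)$ is strictly increasing in $|x|$, and $|x|^{-\gamma}P(x,0)$ tends to a constant $C_*>0$ as $|x|\to\infty$. As $n\to\infty$, $\gamma_n$ converges to a number in $(\frac12,\frac23]$.
\end{theorem}

To discuss stability, let $\cH^k$ be the Hilbert space with norm
\[
\nm{\theta}_k^2:=\sum_{j=0}^k\int_\Omega|\grad^j\theta|^2\jy^{2j-\frac32-(n+1)}\,dy .
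\]
It contains $P$. For densities in $\cH^k$, Darcy's law determines a velocity of sublinear growth up to a horizontal constant, which we fix by $u(0,t)=0$. That is, we work in the frame of the boundary particle at the origin. For axisymmetric solutions this condition is automatic. Our main result, proved in Section \ref{sec_FTBU}, says that blow-up persists under all small perturbations once finitely many parameters are adjusted.

\begin{theorem}\label{thm_stable}
Let $n\ge n_0$, let $k$ be sufficiently large depending on $n$, and let $\mathcal D$ be a dense subspace of $\cH^k$. There are a finite-dimensional subspace $\mathcal E\subset\mathcal D$ and constants $\sigma_0,\kappa,M>0$ with the following property. If $\nm{\theta_0}_k\le\sigma\le\sigma_0$, then for some $e\in\mathcal E$ the solution of \eqref{eq_IPM} with data $P+\theta_0+e$ exists on $[0,T)$ and satisfies
\begin{equation}\label{eq_convergence}
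\nm[\big]{L^{-\gamma}\rho(L\,\cdot\,,t)-P}_k\le M\sigma L^\kappa .
\end{equation}
Moreover,
\[
\nm{\grad\rho(\cdot,t)}_{L^\infty(\Omega)}\approx_n\nm{\grad_x\rho(\cdot,t)}_{L^\infty(\partial\Omega)}\approx_n\frac1{T-t},
\]
and $\rho$ converges locally uniformly as $t\to T$ to a density whose trace has a cusp:
\begin{equation}\label{eq_cusp}
\rho(x,0,T)=C_*|x|^\gamma\big(1+O(|x|^\kappa)\big)\qquad\text{as }x\to0 .
\end{equation}
The same statement holds with $\cH^k$ replaced by its axisymmetric subspace.
\end{theorem}

\begin{corollary}\label{cor_smooth}
For every $n\ge n_0$ there is an axisymmetric $\rho_0\in C_c^\infty(\overline\Omega)$, vanishing at the origin and with trace strictly increasing in $|x|$ for $|x|\le1$, whose finite energy solution is smooth on $[0,T)$ and blows up at time $T$ as described in Theorem \ref{thm_stable}. One can also take $\rho_0$ to be a polynomial times $e^{-|y|^2}$.
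\end{corollary}

\begin{remark}
We do not reach the physical cases $n=1,2$, and we do not compute $n_0$. Nor do we determine the dimension of $\mathcal E$, so we do not claim that the blow-up data form an open set.
\end{remark}

The dimension enters through incompressibility. Fluid that converges on the axis from $n$ horizontal directions is stretched vertically $n$ times faster than it is compressed radially. The region above the floor is therefore constantly refilled with fluid from very near the floor, and $\rho$ becomes almost independent of $z$. This is the assumption made in \cite{KS24}. In Section \ref{sec_limit} we derive the resulting 1D equation and construct a nondegenerate self-similar profile for it. In Section \ref{sec_profile} we perturb from $n=\infty$.

Drivas and Elgindi \cite[Question 6]{DE22} asked, for the Euler equation, whether smooth blow-up in large finite dimension can be obtained from an infinite-dimensional one. Our construction does this for IPM. Perturbing from a limit model is in the spirit of Elgindi \cite{E21}, whose small parameter is the H\"older exponent of the data. The passage in Section \ref{sec_FTBU} from an outgoing profile to stability of finite codimension follows a known scheme, for which see \cite{MRRS22,BCG22,EP23,C26,SWZZ26}.

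\subsection{Notation}

We write $\jy:=(1+|y|^2)^{1/2}$. The relation $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Constants may depend on $n$ in Lemma \ref{lem_Darcy}, in Section \ref{sec_reg} and in Section \ref{sec_FTBU}. Elsewhere in the proofs they do not. A subscript $b$ denotes the restriction to $z=0$. Throughout,
\[
\eps:=\frac2n,\qquad s:=\frac{|x|^2}{2n},\qquad \eta:=\frac1{100},\qquad A_k:=(1+k\eps)\partial_s+\eps s\partial_s^2 .
\]

\section{The limit model and its self-similar profile}\label{sec_limit}

\subsection{Model construction}

We first record the standard facts about Darcy's law, the second line of \eqref{eq_IPM}, that we will need.

\begin{lemma}\label{lem_Darcy}
Let $t_j$ be the root mean square of $\theta$ on the shell $\{y\in\Omega:2^j\le\jy<2^{j+1}\}$, and suppose $t_j\lesssim2^{aj}$ for some $a<1$. Then Darcy's law with density $\theta$ has a solution $u$ whose root mean square on the $i$th shell is $\lesssim\sum_j\min(1,2^{i-j})t_j$. Up to a horizontal constant, it is the only solution of sublinear growth. For balls $B\Subset B'$ and noninteger $r>1$, every solution satisfies
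\begin{equation}\label{eq_Schauder}
\nm u_{C^r(B\cap\Omega)}\lesssim\nm{\grad_x\theta}_{C^{r-1}(B'\cap\Omega)}+\nm u_{L^2(B'\cap\Omega)},
\end{equation}
and likewise with $H^k,H^{k-1}$ in place of $C^r,C^{r-1}$.
\end{lemma}

\begin{proof}
Extend $\theta$ oddly in $z$ and apply the Leray projection to $-\theta e_z$ shell by shell. For $j\ge1$, subtract from the $j$th contribution its value at the origin, which is horizontal by parity. The bound follows from $L^2$ boundedness for neighboring shells, and for the others from the homogeneity of the kernel, which has degree $-(n+1)$. The difference of two solutions is the gradient of a harmonic function with zero Neumann data, so uniqueness is Liouville's theorem. Finally, \eqref{eq_Schauder} is the local estimate for the div-curl system, since the curl of $u$ involves only $\grad_x\theta$.
\end{proof}

Now let $R=R(s,z)$ be an axisymmetric density. On such functions $\Delta_x=A_0$. A direct computation shows that $u=(-xq/n,\,v)$ satisfies Darcy's law if
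\begin{equation}\label{eq_stream}
q=f_z,\qquad v=f+\eps sf_s,\qquad f_{zz}+A_1f=-R_s,\qquad f|_{z=0}=0 .
\end{equation}
Since $L'=-L^\gamma$, the ansatz of Theorem \ref{thm_profile} solves \eqref{eq_IPM} when $U$ is the velocity of $P$ and
\begin{equation}\label{eq_P}
(y+U)\cdot\grad P=\gamma P .
\end{equation}
With $P=nR$, $U=(-xq,\,nv)$ and $\gamma=2\beta_\eps$, this reads
\begin{equation}\label{eq_R}
(1-q)sR_s+\Big(\frac z2+\frac v\eps\Big)R_z=\beta_\eps R .
\end{equation}

As $\eps\to0$, the term $vR_z/\eps$ formally forces $R=R(s)$. The equation for $f$ becomes $f_{zz}+f_s=-R'$, a heat equation in which $-s$ plays the role of time. It gives $q_b=IR$, where
\[
IR(s):=\frac1{\sqrt\pi}\int_0^\infty\frac{R'(s+t)}{t^{1/2}}\,dt=\frac1{2\sqrt\pi}\int_0^\infty\frac{R(s+t)-R(s)}{t^{3/2}}\,dt .
\]
After a rescaling of time, the limit model is thus $\partial_t\rho=s\,\partial_s\rho\,I\rho$, and its profile equation is
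\begin{equation}\label{eq_limit}
(1-IR)\,sR'=\beta R .
\end{equation}

\subsection{The limit profile}

For $\beta\in(0,\frac12)$ we put $\nu:=\frac12-\beta$.

\begin{proposition}\label{prop_limit}
For some $\beta\in(\frac14,\frac13]$, equation \eqref{eq_limit} has a solution $R_0\in C^\infty([0,\infty))$ with $R_0(0)=0$ such that, for all $s\ge0$ and $k\ge0$,
\begin{equation}\label{eq_R0}
R_0'\approx(1+s)^{\beta-1},\qquad R_0''<0,\qquad |R_0^{(k+1)}|\le C^kk!\,(1+s)^{-k}R_0' .
\end{equation}
The function $J:=IR_0$ satisfies $J>0$, $J'<0$ and $J(0)=1-\beta$, and $-sJ'/J\to\nu$ as $s\to\infty$.
\end{proposition}

\begin{proof}
We solve \eqref{eq_limit} near infinity, pass to the inverse Laplace transform, and shoot in $\beta$.

\emph{Step 1: a family of solutions.} For $p<\frac12$ we have $Is^p=c(p)s^{p-1/2}$ with $c(p)=p\,\Gamma(\frac12-p)/\Gamma(1-p)$. Let $p_j:=\beta-j\nu$. The series $R=\sum_{j\ge0}r_js^{p_j}$ with $r_0=1$ solves \eqref{eq_limit} if
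\[
-j\nu r_j=\sum_{i+i'=j-1}c(p_i)p_{i'}r_ir_{i'} .
\]
Since $|c(p_i)|\lesssim i+1$, the numbers $(j+1)|r_j|$ obey the Catalan recursion as an inequality, up to a constant factor. Hence $|r_j|\le C^j$, locally uniformly in $\beta$. For $\xi>0$ define
\[
G:=\sum_{j\ge0}\frac{r_j\xi^{-p_j}}{\Gamma(1-p_j)},\qquad g:=-\xi G',\qquad h:=\xi^{-1/2}g,\qquad H(\xi):=\int_0^\xi h .
\]
The function $\xi^\beta G$ is entire in $\xi^\nu$ and depends continuously on $\beta$. For large $s$, the Laplace transforms of $G$, $g$, $h$ are $R/s$, $R'$, $IR$. So \eqref{eq_limit} becomes
\begin{equation}\label{eq_Volterra}
g=\beta G+h*g .
\end{equation}

\emph{Step 2: a monotone quantity.} Let $\beta\in[\frac14,\frac12)$, and let $\xi_0\in(0,\infty]$ be the first zero of $G$. By \eqref{eq_Volterra}, $g>0$ up to and including $\xi_0$. Put $D:=-\xi g'-g/4$. Applying $\xi\partial_\xi$ to \eqref{eq_Volterra} and using $\xi(a*b)'=a*b+(\xi a')*b+a*(\xi b')$, we find
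\[
D=(\beta-\tfrac14)g+(\xi^{-1/2}D)*g+h*D .
\]
For $\beta>\frac14$ the series shows that $D>0$ near $0$, and the identity then gives $D>0$ on $(0,\xi_0)$. For $\beta=\frac14$ we have $p_1=0$, so $r_1<0$, $r_j=0$ for $j\ge2$, and $D=0$. In both cases $g$ decreases on $(0,\xi_0)$. Hence $h*g\ge Hg$, and $\beta G\le(1-H)g$. Since $(\xi^{1/2}G)'=h\,(G/(2g)-1)$, it follows that
\[
Z:=4\beta\xi^{1/2}G+(H-2\nu)^2\quad\text{is nonincreasing on }(0,\xi_0),\qquad Z(0)=4\nu^2 .
\]
Suppose $\xi_0<\infty$. Then $\int_0^{\xi_0}G=\int_0^{\xi_0}g$, so integrating \eqref{eq_Volterra} gives $1-\beta\le H(\xi_0)$. Thus $Z\ge\beta^2$ on $(0,\xi_0]$. In particular $2\nu\ge\beta$, which means $\beta\le\frac13$.

\emph{Step 3: shooting.} The set of $\beta\in[\frac14,\frac12)$ with $\xi_0<\infty$ is relatively open, because the zero $\xi_0$ is simple. It contains $\frac14$ and is contained in $[\frac14,\frac13]$. From now on let $\beta$ be its supremum. Then $\frac14<\beta\le\frac13$ and $G,g>0$ on $(0,\infty)$. By continuity in the parameter, $Z\ge\beta^2$ on $(0,\infty)$. Since $Z\le4\nu^2$, we have $H(\infty)<\infty$. The inequality $\beta\xi^{1/2}G\le\xi h$ then gives $\liminf_{\xi\to\infty}\xi^{1/2}G=0$, and so $|H(\infty)-2\nu|\ge\beta$.

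The three Laplace transforms now converge for all $s>0$. They define a concave increasing solution $R_0$ of \eqref{eq_limit} with $R_0(0)=G(\infty)=0$, for which $J$ is positive and strictly decreasing with $J(0)=H(\infty)$. Concavity gives $sR_0'\le R_0$, and hence $J(0)\le1-\beta$. If $J(0)\le2\nu$, then $sR_0'/R_0=\beta/(1-J)\le\frac12$. This gives $R_0\gtrsim\sqrt s$ near $0$ and $J(0)=\infty$, which is absurd. Therefore $J(0)\ge2\nu+\beta=1-\beta$, and equality holds.

\emph{Step 4: regularity at $s=0$.} We now know that $sR_0'/R_0\to1$ as $s\to0$. So $R_0'\lesssim s^{-1/4}$ near $0$, and $J$ is H\"older continuous up to $0$. By \eqref{eq_limit},
\[
R_0(s)=Cs\exp\int_0^s\Big(\frac\beta{1-J(s')}-1\Big)\frac{ds'}{s'} .
\]
Thus $R_0'$ has the same H\"older regularity as $J$. On the other hand $J$, a half-order integral of $R_0'$, has half a derivative more. Hence $R_0\in C^\infty([0,\infty))$, and the moments $\mu_j:=\int_0^\infty\xi^jg$ are finite for $j\ge-\frac12$, with $\mu_{-1/2}=1-\beta$. Taking integer moments of \eqref{eq_Volterra} gives
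\[
\frac{\beta j}{j+1}\,\mu_j=\sum_{i=1}^j\binom ji\mu_{i-1/2}\,\mu_{j-i} .
\]
Let $S(t):=\sum_{j=1}^l\mu_jt^j/j!$ and $a:=\beta/(16\mu_0)$. Using $\mu_{i-1/2}\le a\mu_i+\mu_{i-1}/a$, we obtain
\[
\tfrac\beta2S\le\big(aS+\tfrac ta(\mu_0+S)\big)(\mu_0+S) .
\]
For $t\le t_0$, with $t_0>0$ independent of $l$, this excludes $S=\mu_0$. So $S<\mu_0$ there, and $\int e^{t_0\xi}g<\infty$. Consequently $R_0'$ is holomorphic in $\operatorname{Re}s>-t_0$, with $|R_0'(s)|\le R_0'(\operatorname{Re}s)$. Cauchy's estimates and the series of Step 1 give the remaining claims.
\end{proof}

From now on $\beta$ is fixed, so that $\frac16\le\nu<\frac14<\beta$ and $5\eta\le\nu/2$.

\subsection{Nondegeneracy}

The next lemma says that the linearization of \eqref{eq_limit}, with the exponent $\beta=1-IR(0)$ allowed to vary, has no kernel once the scaling is fixed.

\begin{lemma}\label{lem_nondeg}
Let $\theta\in C^\infty([0,\infty))$ satisfy $\theta(0)=\theta'(0)=0$ and $|\theta^{(k)}|\lesssim(1+s)^{\beta+\eta-k(1-\eta)}$ for $k\le2$. If
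\[
(1-J)s\theta'-\beta\theta=sR_0'\,I\theta-I\theta(0)R_0,
\]
then $\theta=0$.
\end{lemma}

\begin{proof}
Write $\theta=sR_0'w$, so that $w$ is smooth and $w(0)=0$. Using \eqref{eq_limit} and its derivative, the equation becomes
\[
\cM w:=(1-J)sw'+sJ'w-I(sR_0'w)=\mu(1-J),\qquad \mu:=-I\theta(0)/\beta .
\]
By scaling, $I(sR_0')=sJ'+J/2$. Together with $sR_0'J=sR_0'-\beta R_0$, this gives
\begin{equation}\label{eq_affine}
\cM(a+bJ)=-(a/2+\nu b)J\qquad\text{for all constants }a,b .
\end{equation}
Replacing $\theta$ by $-\theta$, we may assume $\mu\ge0$. The growth assumptions give $sw'=\mu+O(s^{2\eta-\nu})$ at infinity. Hence the continuous function
\[
\zeta:=\frac{(w/J)'}{(1/J)'}=w-\frac{Jw'}{J'}
\]
tends to $+\infty$ if $\mu>0$, and to a finite limit if $\mu=0$.

Suppose that $\zeta$ is not constant. After one more change of sign in the case $\mu=0$, it attains its minimum $a$ at some $s_0\ge0$ and is not constant on $[s_0,\infty)$. Choose $b$ so that $\widetilde w:=w-a-bJ$ vanishes at $s_0$. Then $(\widetilde w/J)'=(\zeta-a)(1/J)'\ge0$. So $\widetilde w$ is nonnegative and not identically zero on $[s_0,\infty)$, and $\widetilde w'(s_0)=s_0\widetilde w''(s_0)=0$. The local terms of $\cM\widetilde w$ therefore vanish at $s_0$ together with their first derivatives. For $\widetilde\theta:=sR_0'\widetilde w$ we have
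\[
I\widetilde\theta(s_0)=\frac1{2\sqrt\pi}\int_0^\infty\frac{\widetilde\theta(s_0+t)}{t^{3/2}}\,dt>0,\qquad
(I\widetilde\theta)'(s_0)=\frac3{4\sqrt\pi}\int_0^\infty\frac{\widetilde\theta(s_0+t)}{t^{5/2}}\,dt>0 .
\]
Thus $(\cM\widetilde w/J)'(s_0)<0$. But $(\cM\widetilde w/J)'=\mu(1/J)'\ge0$ by \eqref{eq_affine}, a contradiction.

Hence $\zeta$ is constant, $\mu=0$ and $w=a+bJ$. The conditions $a/2+\nu b=0$ and $w(0)=a+(1-\beta)b=0$ force $a=b=0$.
\end{proof}

\section{The profile in finite dimension}\label{sec_profile}

We now solve \eqref{eq_stream} and \eqref{eq_R} for small $\eps$. Uniformly in $\eps$, the map from $R$ to $q$ and $v/z$ loses derivatives in $s$. We compensate by working with functions analytic in $s$, on which the inverse of the transport operator gains one derivative.

\subsection{Norms and the velocity}

Set
\[
N:=1+s+z^2,\qquad W:=N^{\beta+\eta},\qquad m:=(z^2/N)^{1/4},\qquad \omega:=(1+s)^{1-\eta} .
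\]
Let $\delta>0$ be a small constant independent of $\eps$. For a weight $w$, define
\[
[F]_{k,w}:=\frac{\delta^k}{k!}\sup\frac{\omega^k|\partial_s^kF|}{w},\quad
\nm F_{w,p}:=\sum_{k\ge0}(k+1)^p[F]_{k,w},\quad
\nm F_{w,*}:=\sum_{k\ge0}\min(k+1,\eps^{-1})^\eta[F]_{k,w} .
\]
For $p\ge0$, and also for $p=*$, Leibniz's rule gives $\nm{FG}_{ww',p}\le\nm F_{w,p}\nm G_{w',p}$. For $p\ge0$ we also have $\nm{sF_s}_{(1+s)^\eta w,p}\lesssim\nm F_{w,p+1}$.

Call $F>0$ a \emph{symbol} if $|\partial_s^kF|\le C^kk!(1+s)^{-k}F$. Then $1/F$ is a symbol too, and $\nm F_{F,2}\lesssim1$ when $\delta$ is small. The velocity of the limit profile is given by
\[
f_0:=\int_0^\infty R_0'(s+t)\erf\Big(\frac z{2\sqrt t}\Big)dt,\qquad q_0:=\partial_zf_0=\int_0^\infty R_0'(s+t)\frac{e^{-z^2/4t}}{\sqrt{\pi t}}\,dt,\qquad Y:=\frac z2+\frac{f_0}\eps .
\]
By \eqref{eq_R0}, the functions $f_0$, $q_0$, $J-q_0$, $1-q_0$ and $Y$ are symbols, $f_0$ and $q_0$ decrease in $s$, and
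\begin{equation}\label{eq_f0}
f_0\approx zN^{-\nu},\quad q_0\lesssim N^{-\nu},\quad 1-q_0\ge\beta,\quad J-q_0\lesssim m(1+s)^{-\nu},\quad Y\approx z\Lambda,
\end{equation}
where $\Lambda:=1+\eps^{-1}N^{-\nu}$.

We look for $R=R_0+\theta$ and split $\theta=\theta_b+\varphi$, so that $\varphi$ vanishes at $z=0$. Let $X$ be the Banach space of functions $\theta$ with $\theta(0,z)=0$ and $\theta_b'(0)=0$, whose $s$-derivatives are continuous on $[0,\infty)^2$ and $C^1$ for $z>0$, with norm
\[
\nm\theta_X:=\nm{\theta_b}_{W_b,3/2}+\nm\varphi_{mW,1}+\nm{z\varphi_z}_{mWN^\eta,0} .
\]
Let $X_b$ be the subspace of functions independent of $z$. Note that $\nm{s\partial_sf_0}_X\lesssim1$.

\begin{lemma}\label{lem_velocity}
Let $\eps\le\frac13$. For $\Theta\in X$ there is a solution $f$ of $f_{zz}+A_1f=-\Theta_s$, $f_b=0$, linear in $\Theta$, such that $Q[\Theta]:=f_z$ and $V[\Theta]:=f+\eps sf_s$ satisfy
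\begin{equation}\label{eq_velocity}
\nm V_{zN^{4\eta-\nu},*}+\nm Q_{N^{4\eta-\nu},*}+\nm{Q-Q_b}_{m(1+s)^{4\eta-\nu},*}+\nm{Q_b}_{(1+s)^{2\eta-\nu},1/2}\lesssim\nm\Theta_X .
\end{equation}
If $\Theta\in X_b$, then also $\nm{Q_b}_{(1+s)^{2\eta-\nu},1}\lesssim\nm\Theta_X$, and the same bound holds for $I\Theta$.
\end{lemma}

\begin{proof}
\emph{Step 1: the horizontal semigroup.} The operator $A_k$ is the radial Laplacian in dimension $n+2k$, written in the variable $s$. So $e^{tA_k}$ is a Markov semigroup, and $\partial_s^ke^{tA_0}=e^{tA_k}\partial_s^k$. A computation gives $A_k(1+s)^{-r}\le0$ for $0\le r\le k+2$. For $0\le a\le\frac12$ it follows that
\begin{equation}\label{eq_Markov}
e^{tA_k}\big[N^a(1+s)^{-r}\big]\lesssim(N+t)^a(1+s)^{-r}\qquad\text{if }\tfrac12\le r\le k+2\text{ or }k=r=0,
\end{equation}
uniformly in $k$. In the first case use $N^a\le z^{2a}+(1+s)^a$, and in the second use Jensen's inequality.

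Define
\[
D_t:=e^{tA_0}\Theta-\Theta,\qquad \widetilde D_t:=\int_0^te^{t'A_1}\Theta_s\,dt' .
\]
Since $A_0=(1+\eps s\partial_s)\partial_s$, we have $(1+\eps s\partial_s)\widetilde D_t=D_t$, that is,
\begin{equation}\label{eq_average}
\widetilde D_t(s,z)=\int_0^1D_t(s\lambda^\eps,z)\,d\lambda .
\end{equation}
This average preserves bounds of the form $|\partial_s^kF|\le\omega^{-k}(N+t)^a$, because $\lambda^\eps(1+s)\le1+s\lambda^\eps$.

Write $|F|_k:=(\delta\omega)^k|\partial_s^kF|/k!$, and put
\[
a_k:=\sum_{i=k}^{k+2}[\Theta]_{i,W},\qquad b_k:=[z\Theta_z]_{k,mWN^\eta},\qquad c_k:=(k+1)a_k+b_k,
\]
so that $\sum c_k\lesssim\nm\Theta_X$. We estimate $D_t$ both directly and through $\partial_s^kD_t=\int_0^te^{t'A_k}A_k\partial_s^k\Theta\,dt'$. We estimate $\widetilde D_t$ both through \eqref{eq_average} and through its definition. By \eqref{eq_Markov},
\begin{equation}\label{eq_Dt}
|D_t|_k\lesssim a_k(N+t)^{\beta+\eta}\min\Big(1,\frac{t\lambda_k}{(1+s)^{1-2\eta}}\Big),\qquad \lambda_k:=(k+1)(1+\eps k),
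\end{equation}
and $\widetilde D_t$ obeys the same bound with $\lambda_k$ replaced by $k+1$.

\emph{Step 2: the solution.} Let $S_t$ be the Dirichlet heat semigroup in $z$. Since $\beta+\eta<\frac12$, both $S_t\widetilde D_t$ and $S_te^{tA_1}\Theta_s$ tend to zero locally uniformly as $t\to\infty$. Therefore
\[
f:=\lim_{t_1\to\infty}\int_0^{t_1}S_te^{tA_1}\Theta_s\,dt=-\int_0^\infty(\partial_tS_t)\widetilde D_t\,dt
\]
solves the equation, and $V=-\int_0^\infty(\partial_tS_t)D_t\,dt$. By the Gaussian formula for $S_t$, if $|F|\le(N+t)^{\beta+\eta}$ then
\[
|\partial_z^j(\partial_tS_t)F|\lesssim t^{-1-j/2}(N+t)^{\beta+\eta}\quad(j\le2),\qquad |(\partial_tS_t)F|\lesssim t^{-1}\min(1,z/\sqrt t)(N+t)^{\beta+\eta}.
\]
We insert \eqref{eq_Dt} and integrate in $t$. This gives, everywhere,
\begin{equation}\label{eq_Q1}
|Q|_k\lesssim(k+1)^{1/2}a_kW(1+s)^{\eta-1/2},\qquad |V|_k\lesssim\lambda_k^{1/2}a_k\,zN^{2\eta-\nu} .
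\end{equation}
For $V$ in the region $z^2\ge1+s$, the integral is $\lesssim a_kW\log(2N\lambda_k)$, which implies the stated bound. For $z^2\le1+s$, we interpolate between $j=1$ and $j=2$ to get
\[
|Q-Q_b|_k\lesssim(k+1)^{3/4}a_k\,z^{1/2}W(1+s)^{-\frac34(1-2\eta)}\lesssim(k+1)^{3/4}a_k\,m(1+s)^{4\eta-\nu} .
\]
Since $\lambda_k^{1/2}\min(k+1,\eps^{-1})^\eta\lesssim k+1$, these estimates prove the lemma, except for the bounds on $Q$ and $Q-Q_b$ in the region $z^2\ge1+s$. The statement about $I$ is the case $\eps=0$, in which $e^{tA_k}$ is a translation.

\emph{Step 3: the region $z^2\ge1+s$.} Here $N\approx z^2$. By \eqref{eq_Dt}, the times $t\le1/N$ and $t\ge z^2$ contribute at most $C(k+1)a_kN^{\eta-\nu}$ to $|Q|_k$. For the remaining times we use
\[
\partial_zS_tF=S_t^{\mathrm{Neu}}F_z+(\pi t)^{-1/2}e^{-z^2/4t}F_b,
\]
where $S_t^{\mathrm{Neu}}$ is the Neumann heat semigroup. By \eqref{eq_Markov} and \eqref{eq_average}, $|\partial_z\widetilde D_t|_k\lesssim b_kz^{-1/2}(N+t)^{\beta+2\eta-1/4}$ for all $s$ and $z$. So for $1/N\le t\le z^2$ the integrand of $|Q|_k$ is $\lesssim c_kt^{-1}N^{2\eta-\nu}$, and altogether $|Q|_k\lesssim c_kN^{3\eta-\nu}$. On the other hand, \eqref{eq_Q1} gives $|Q|_k\lesssim c_k(k+1)^{-1/2}N^{1/2+\eta-\nu}$. The geometric mean of the two bounds, with weights $1-2\eta$ and $2\eta$, is
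\[
|Q|_k\lesssim c_k(k+1)^{-\eta}N^{4\eta-\nu} .
\]
This is the required bound for $Q$. It also gives the one for $Q-Q_b$, since $m\approx1$ in this region.
\end{proof}

\subsection{The linear operators}

Define
\[
\cT:=Y\partial_z+(1-q_0)s\partial_s-\beta,\qquad \cT_b:=(1-J)s\partial_s-\beta .
\]
The large factor in $Y$ makes $\cT^{-1}$ small on functions that vanish at the floor and decay relative to $W$.

\begin{lemma}\label{lem_interior}
Let $\delta$ and $\eps$ be small. Suppose that $F$ and its $s$-derivatives are continuous, $F(0,z)=0$ and $\nm F_{mW,0}<\infty$. Then $\cT\varphi=F$ has a unique solution $\varphi=\cT^{-1}F\in X$ with $\varphi_b=0$, and
\[
\nm\varphi_X\lesssim\min\Big\{\nm F_{mW,0},\ \ \eps^\eta\nm F_{mWN^{-\nu/2},*},\ \ \eps\nm F_{mWN^{-\nu},1}\Big\} .
\]
\end{lemma}

\begin{proof}
We have $mW=z^{1/2}N^a$ with $a=\beta+\eta-\frac14>0$. By \eqref{eq_f0}, for small $\eps$,
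\[
\frac{\cT(mW)}{mW}\ge\eta+\frac{f_0}{2\eps z}-a\,\frac{1+sq_0}N\gtrsim\Lambda .
\]
Integrating along backward characteristics, on which $s$ and $z$ decrease, we obtain uniqueness among functions bounded by a multiple of $mW$.

Put $B:=(1-q_0)s/Y$. Divide the equation by $Y$, differentiate $k$ times in $s$, and multiply by $Y$. This gives
\[
(\cT+kYB_s)\partial_s^k\varphi=Y\partial_s^k\frac FY-\sum_{i=2}^k\binom kiY\partial_s^iB\;\partial_s^{k-i+1}\varphi+\beta\sum_{i=1}^k\binom kiY\partial_s^i\Big(\frac1Y\Big)\partial_s^{k-i}\varphi .
\]
Since $q_0$ and $Y$ decrease in $s$, we have $YB_s\ge1-q_0$. Also $s\partial_s\log\omega\le1-\eta$. Therefore
\[
(\cT+kYB_s)(mW\omega^{-k})\ge(c\Lambda+k\eta\beta)\,mW\omega^{-k} .
\]
First solve the equation in $z\ge z_0>0$, with zero data at $z_0$. The symbol bounds give $|Y\partial_s^iB|\le C^ii!(1+s)^{1-i}$ and $|Y\partial_s^i(1/Y)|\le C^ii!(1+s)^{-i}$. Comparison along characteristics then yields
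\begin{equation}\label{eq_transport}
(k+1)[\varphi]_{k,mW}\le C\sup\Big(\frac{k+1}{k+\Lambda}\,\frac{Y|F/Y|_k}{mW}\Big)+C\sum_{i=1}^k(C\delta)^i(k-i+1)[\varphi]_{k-i,mW},
\end{equation}
with $C$ independent of $\delta$, $\eps$ and $z_0$. When we sum over $k\le k_1$, the last term is absorbed for small $\delta$, uniformly in $k_1$. For the first term we use the product rule for our norms and
\[
\frac{k+1}{k+\Lambda}\lesssim\min\Big\{1,\ \ \eps^\eta\min(k+1,\eps^{-1})^\eta N^{\nu/2},\ \ \eps(k+1)N^\nu\Big\} .
\]
This bounds $\nm\varphi_{mW,1}$ as claimed. Now let $z_0\to0$, using the Arzel\`a--Ascoli theorem. The bound on $z\varphi_z$ follows from $z\varphi_z=(z/Y)\big(F-(1-q_0)s\varphi_s+\beta\varphi\big)$ and $z/Y\approx1/\Lambda$.
\end{proof}

For functions of $s$ with $R(0)=0$, let $\cB(q;R):=qsR'-q(0)R$. This function vanishes at $s=0$ together with its derivative, and
\begin{equation}\label{eq_B}
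\nm{\cB(q;R)}_{W_b,1/2}\lesssim\nm q_{(1+s)^{-\eta},1/2}\nm R_{W_b,3/2} .
\end{equation}

\begin{lemma}\label{lem_boundary}
Let $\delta$ be small. If $F(0)=F'(0)=0$ and $\nm F_{W_b,1/2}<\infty$, then $\cT_b\theta=F$ has a unique solution $\theta=\cT_b^{-1}F\in X_b$, and $\nm\theta_X\lesssim\nm F_{W_b,1/2}$. Moreover, for small $\eps$ the operator
\[
\mathcal K_\eps\theta:=\theta-\cT_b^{-1}\cB(Q_b[\theta];R_0)
\]
is invertible on $X_b$, with inverse bounded uniformly in $\eps$.
\end{lemma}

\begin{proof}
The solution is
\[
\theta(s)=R_0(s)\int_0^s\frac{F(s')}{(1-J(s'))\,s'R_0(s')}\,ds' .
\]
This formula bounds $[\theta]_{k,W_b}$ for each fixed $k$. For $k\ge2/\eta$ we argue as for \eqref{eq_transport}, now with $B=(1-J)s$, using
\[
(\cT_b+kB')(W_b\omega^{-k})\ge(k\eta-1)\beta\,W_b\omega^{-k} .
\]
Multiplying by $(k+1)^{1/2}$ and summing proves the first claim.

Consider $Q_b$ and $I$ as maps from $X_b$ to the space with norm $\nm\cdot_{(1+s)^{-\eta},1/2}$. By the last statement of Lemma \ref{lem_velocity}, large $k$ and large $s$ contribute uniformly little to this norm. By Arzel\`a--Ascoli, $I$ is therefore compact. Next, for $\theta\in X_b$,
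\[
\partial_s^kQ_b[\theta]=\frac1{2\sqrt\pi}\int_0^\infty t^{-3/2}\int_0^te^{t'A_{k+1}}\theta^{(k+1)}\,dt'\,dt .
\]
For fixed $k$, the transition probability of $e^{t'A_{k+1}}$ from $s$ has mean $s+t'+O(\eps)$ and variance $O(\eps)$, locally uniformly in $(s,t')$. The functions $\theta^{(k+1)}$ are uniformly Lipschitz on the unit ball of $X_b$, and \eqref{eq_Dt} controls small and large $t$. Hence $Q_b\to I$ in operator norm as $\eps\to0$.

By \eqref{eq_B}, $\mathcal K_\eps$ thus converges in norm to a compact perturbation of the identity. The limit is injective by Lemma \ref{lem_nondeg}, and so it is invertible.
\end{proof}

We now fix $\delta$.

\subsection{The fixed point}

\begin{proposition}\label{prop_fixed}
For small $\eps$ there is $\theta\in X$ with $\nm\theta_X\lesssim\eps$ such that $R=R_0+\theta$ solves \eqref{eq_stream} and \eqref{eq_R}, with $\beta_\eps=1-q(0,0)=\beta+O(\eps)$. Moreover,
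\begin{equation}\label{eq_outgoing}
1-q\ge\frac\beta2,\qquad \frac z2+\frac v\eps\ge\frac z4,\qquad |q|+\frac{|v|}z\lesssim N^{4\eta-\nu} .
\end{equation}
\end{proposition}

\begin{proof}
Since $\partial_z^2f_0+\partial_sf_0=-R_0'$, we have
\[
\partial_z^2f_0+A_1f_0=-\partial_s(R_0-\eps s\partial_sf_0) .
\]
Given $\theta$, put $\Theta:=\theta+\eps s\partial_sf_0$, $Q:=Q[\Theta]$ and $V:=V[\Theta]$. Then $R=R_0+\theta$ satisfies \eqref{eq_stream} with
\[
q=q_0+Q,\qquad \frac z2+\frac v\eps=Y(1+E),\qquad E:=\frac{\eps s\partial_sf_0+V}{\eps Y} .
\]
Set $\beta_\eps:=\beta-Q(0,0)$. The restriction of \eqref{eq_R} to $z=0$ is $\cT_b\theta_b=\cB(Q_b;R_0+\theta_b)$. Equivalently,
\begin{equation}\label{eq_fp1}
\mathcal K_\eps\theta_b=\cT_b^{-1}\Big(\cB\big(Q_b[\varphi+\eps s\partial_sf_0];R_0\big)+\cB(Q_b;\theta_b)\Big) .
\end{equation}
Subtracting the boundary equation from \eqref{eq_R} leaves
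\[
Y(1+E)\varphi_z+(1-q)s\varphi_s-\beta_\eps\varphi=(q-q_b)sR_b' .
\]
After division by $1+E$, this becomes
\begin{equation}\label{eq_fp2}
\varphi=\cT^{-1}(F_0+F_1+F_2),
\end{equation}
where
\begin{align*}
F_0&:=(q_0-J)sR_0',\\
F_1&:=(1+E)^{-1}\big[(Q-Q_b)sR_b'+(q_0-J)s\theta_b'-EF_0\big],\\
F_2&:=(1+E)^{-1}\big[Qs\varphi_s-Q(0,0)\varphi+E\big((1-q_0)s\varphi_s-\beta\varphi\big)\big].
\end{align*}

We work in the ball $\nm\theta_X\le M\eps$, where $M\ge1$ is fixed below. Since $\eps Y\approx z(\eps+N^{-\nu})$ and
\[
\frac{N^{4\eta-\nu}}{\eps+N^{-\nu}}\le\min\big(N^{4\eta},\ \eps^{-1/2}N^{-\eta}\big),
\]
Lemma \ref{lem_velocity} gives
\[
\nm E_{N^{4\eta},*}\lesssim M\eps,\qquad \nm E_{N^{-\eta},*}\lesssim M\eps^{1/2},\qquad \nm Q_{N^{-\eta},*}\lesssim M\eps .
\]
The Lipschitz constants of these three quantities with respect to $\theta$ are $O(1)$, $O(\eps^{-1/2})$ and $O(1)$. In particular, $(1+E)^{-1}$ is given by a Neumann series in $\nm\cdot_{1,*}$. We now use \eqref{eq_f0}, \eqref{eq_velocity}, the product rules, and the inequalities $\beta>\nu$ and $5\eta\le\nu/2$. They yield
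\[
\nm{F_0}_{mWN^{-\nu},1}\lesssim1,\qquad \nm{F_1}_{mWN^{-\nu/2},*}\lesssim M\eps,\qquad \nm{F_2}_{mW,0}\lesssim M^2\eps^{3/2} .
\]
In these norms the Lipschitz constants of $F_1$ and $F_2$ are $O(1)$ and $O(M\eps^{1/2})$. All three functions vanish at $s=0$.

Given $\theta$, define $\varphi^+$ as the right side of \eqref{eq_fp2}. Lemma \ref{lem_interior}, with its three bounds applied to the three terms, gives
\[
\nm{\varphi^+}_X\lesssim\eps+M\eps^{1+\eta}+M^2\eps^{3/2},
\]
with Lipschitz constant $O(\eps^\eta+M\eps^{1/2})$. Then define $\theta_b^+$ by \eqref{eq_fp1}, with $\varphi^+$ in place of $\varphi$ in the first term on the right. By Lemma \ref{lem_boundary}, \eqref{eq_velocity} and \eqref{eq_B},
\[
\nm{\theta_b^+}_X\lesssim\nm{\varphi^+}_X+\eps+M^2\eps^2,
\]
with a Lipschitz constant of the same order. Choosing $M$ large and then $\eps$ small, we see that $\theta\mapsto\theta_b^++\varphi^+$ is a contraction of the ball. Its fixed point solves \eqref{eq_R}, and \eqref{eq_outgoing} follows from the bounds on $Q$, $V$ and $E$.
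\end{proof}

In particular $|R(s,z)-R_0(s)|\lesssim\eps W$. This is the sense in which the closure of \cite{KS24} is asymptotically exact.

\subsection{Smoothness and behavior at infinity}\label{sec_reg}

From here on $n$ is large and fixed. So far we have little regularity in $z$. We recover it by alternating between Darcy's law and the transport equation.

\begin{proof}[Proof of Theorem \ref{thm_profile}]
Let $P=nR$, $U=(-xq,nv)$, $\gamma=2\beta_\eps$ and $\bV:=y+U$. Then \eqref{eq_P} holds and $\gamma\to2\beta\in(\frac12,\frac23]$. By \eqref{eq_outgoing}, $y\cdot\bV\gtrsim|y|^2$ and $|U|\lesssim\jy^{3/4}$. Since $\theta\in X$, we have $|\grad_x^kP|\lesssim_k\jy$ for every $k$, and $\grad_xP$ is locally $C^{1/2}$ with polynomially growing norms. By \eqref{eq_Schauder}, $U\in C^{3/2}_{\rm loc}(\overline\Omega)$. Let $\Phi_\tau$ be the flow of $\bV$. Every backward trajectory converges to the origin, and $P\circ\Phi_\tau=e^{\gamma\tau}P$.

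\emph{Step 1: a formula for $P$.} Near the origin $P=\frac12R_0'(0)|x|^2(1+o(1))$. Also $\gamma/2=1-q(0)$. Hence $P=\frac12R_0'(0)|\Xi|^2$, where
\begin{equation}\label{eq_Xi}
\Xi:=\lim_{\tau\to\infty}e^{\gamma\tau/2}\,x\circ\Phi_{-\tau}=x\exp\int_0^\infty(q-q(0))\circ\Phi_{-\tau}\,d\tau .
\end{equation}
The backward trajectory from $y$ spends time $\log\jy+O(1)$ outside the unit ball, and the integral of $|q|$ over that time is bounded. This gives $P\approx|x|^2\jy^{\gamma-2}$.

In particular $|R|\lesssim(1+s)W/N$. Interpolating on $[s,s+\omega]$ with the bound $\omega^2|R_{ss}|\lesssim W$, we get $\omega|R_s|\lesssim W\sqrt{(1+s)/N}$. Therefore
\begin{equation}\label{eq_decay}
|\grad_xP|\lesssim N^{2\eta-\nu}\lesssim\jy^{-1/4} .
\end{equation}

\emph{Step 2: the induction hypothesis.} For $\lambda\ge1$ let $P_\lambda:=\lambda^{-\gamma}P(\lambda\,\cdot)$ and $U_\lambda:=\lambda^{-1}U(\lambda\,\cdot)$. Their norms are taken on $\{\frac12\le|y|\le2\}\cap\Omega$; by scaling, the choice of annulus does not matter. Consider the statement
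\[
(\mathrm H_r):\qquad U\in C^r_{\rm loc}(\overline\Omega)\quad\text{and}\quad\nm{U_\lambda}_{C^r}\lesssim\lambda^{-1/8} .
\]
Note that $U_\lambda=O(\lambda^{-1/4})$ is a velocity for the density $\lambda^{\gamma-1}P_\lambda$. Interpolating \eqref{eq_decay} with the polynomial $C^{1/2}$ bound and applying \eqref{eq_Schauder}, we obtain $(\mathrm H_r)$ for some irrational $r>1$. We will show that $(\mathrm H_r)$ implies $(\mathrm H_{r+1/20})$.

\emph{Step 3: from $U$ to $P$.} Assume $(\mathrm H_r)$. The matrix $\grad\bV(0)$ is diagonal, with smallest entry $\gamma/2$. By the chain rule, the $C^r$ norm of $\Phi_{-\tau}$ on a compact set is $O(e^{-a\tau})$ for every $a<\gamma/2$. The function $F:=(q-q(0))x$ is $C^r$, since $-xq$ is the horizontal part of $U$, and it vanishes at the origin with its gradient. So the $C^r$ norm of $F\circ\Phi_{-\tau}$ is $O(e^{-\min(r,2)a\tau})$. As
\[
\Xi=x+\int_0^\infty e^{\gamma\tau/2}F\circ\Phi_{-\tau}\,d\tau,
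\]
we conclude that $P\in C^r_{\rm loc}(\overline\Omega)$.

Next, $w(\tau):=e^\tau\lambda^{-1}\Phi_{-\tau}(\lambda y)$ solves $\dot w=-U_{\lambda e^{-\tau}}(w)$ with $w(0)=y$. Fix a large $\lambda_0$. By $(\mathrm H_r)$, the integral over $0\le\tau\le\log(\lambda/\lambda_0)$ of the $C^r$ norm of this field is small. At the final time, $w$ is therefore close to the identity in $C^r$, and $P_\lambda=P_{\lambda_0}\circ w$. Thus $\nm{P_\lambda}_{C^r}\lesssim1$.

\emph{Step 4: from $P$ to $U$.} We have $\nm{P_\lambda}_{C^r}\lesssim1$ and $|\grad_x^kP_\lambda|\lesssim_k\lambda^{2k}$ for all $k$. Localize $P_\lambda$ and extend it across $z=0$ by a higher order reflection, which preserves both bounds. A Littlewood--Paley block with total frequency $2^j$ and horizontal frequency $2^i\lesssim2^j$ then has size
\[
\lesssim_k\min\big(2^{-jr},\ (\lambda^22^{-i})^k\big) .
\]
Blocks with $2^i\ge\lambda^22^{j/2}$ are negligible. For the others, $2^i\lesssim\min(2^j,\lambda^22^{j/2})\le\lambda^{1/5}2^{19j/20}$. Hence
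\[
\nm{\grad_xP_\lambda}_{C^{r-1+1/20}}\lesssim\lambda^{1/5} .
\]
The same argument with $\lambda=1$ applies on every compact set. Since $\gamma-1+\frac15\le-\frac18$ for large $n$, \eqref{eq_Schauder} gives $(\mathrm H_{r+1/20})$.

By induction, $P$ and $U$ are smooth and $|\grad^jP|\lesssim\jy^{\gamma-j}$. Lemma \ref{lem_Darcy} gives the same bounds for $U$, which completes \eqref{eq_bounds}. Finally, on the boundary $(1-q)\,x\cdot\grad_xP=\gamma P$, with $1-q>0$ and $q=O(|x|^{\gamma-1})$. This proves the claims about the trace.
\end{proof}

\section{Finite time blow-up for smooth data}\label{sec_FTBU}

Let $\bU\theta$ denote the velocity from Lemma \ref{lem_Darcy}, normalized to vanish at the origin, so that $U=\bU P$. For $k>(n+1)/2$, the operator $\bU$ is bounded on $\cH^k$. This follows from Schur's test in the dyadic bound of Lemma \ref{lem_Darcy}, together with the local Sobolev estimate on each rescaled shell.

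Write $\rho=L^\gamma(P+\theta)(y/L,\tau)$ with $\tau=-\log L$. Then \eqref{eq_IPM} becomes
\begin{equation}\label{eq_theta}
\partial_\tau\theta=\cL\theta-\bU\theta\cdot\grad\theta,\qquad \cL\theta:=\gamma\theta-\bV\cdot\grad\theta-\bU\theta\cdot\grad P .
\end{equation}
By \eqref{eq_bounds}, the first two terms of $\cL$ generate a strongly continuous semigroup on $\cH^k$, with core $C_c^\infty(\overline\Omega)$, and the third is bounded. So $\cL$ generates a semigroup as well. Define
\[
[\theta]_k^2:=\nm[\big]{\jy^{(\gamma-1)/2}\theta}_{k-1}^2+\nm[\big]{\jy^{(\gamma-1)/2}\bU\theta}_{k-1}^2 .
\]
For large $k$ we have $[\theta]_k\lesssim\nm\theta_{k-1}$. By Rellich's theorem and the decay of the weight, this quadratic form is compact on $\cH^k$.

\begin{proposition}\label{prop_energy}
For every sufficiently large $k$ there are $\kappa_0>0$ and an inner product $(\cdot,\cdot)_k$ on $\cH^k$, equivalent to the original one, such that for $\theta\in C_c^\infty(\overline\Omega)$
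\begin{gather}
(\cL\theta,\theta)_k\le-\kappa_0(\theta,\theta)_k+C[\theta]_k^2,\label{eq_dissipative}\\
|(\bU\theta\cdot\grad\theta,\theta)_k|\lesssim\nm\theta_k^3,\qquad \nm{\bU\theta\cdot\grad\theta}_{k-1}\lesssim\nm\theta_k^2 .\label{eq_nonlinear}
\end{gather}
\end{proposition}

We postpone the proof and first deduce the main results. By the usual energy method, these estimates give local well-posedness of \eqref{eq_theta} in $\cH^k$, continuation as long as $\nm\theta_k$ stays bounded, and continuous dependence on the data in $\cH^{k-1}$.

\begin{proof}[Proof of Theorem \ref{thm_stable}]
Take $k$ so large that Proposition \ref{prop_energy} holds for both $k-1$ and $k$, with a common $\kappa_0$. On $\cH^{k-1}$, write $[\theta]_{k-1}^2=(K\theta,\theta)_{k-1}$ with $K$ compact. By \eqref{eq_dissipative}, $e^{\tau(\cL-CK)}$ has norm at most $e^{-\kappa_0\tau}$. By Duhamel's formula it differs from $e^{\tau\cL}$ by a compact operator. So $e^{\tau\cL}$ is a quasi-compact semigroup.

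For such a semigroup, the spectrum of the generator in $\{\operatorname{Re}\mu\ge0\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary invariant subspace \cite[Section V.3]{EN00}. Let $\Pi$ be the spectral projection for these eigenvalues, and choose $0<\kappa<\kappa_0/2$ with
\[
\nm{e^{\tau\cL}(1-\Pi)\theta}_{k-1}\lesssim e^{-2\kappa\tau}\nm\theta_{k-1} .
\]
On the range of $\Pi$ choose a Euclidean norm $|\cdot|$ for which $\cL\xi\cdot\xi\ge-\frac\kappa2|\xi|^2$. Since $\mathcal D$ is dense in $\cH^{k-1}$, it has a subspace $\mathcal E$ that $\Pi$ maps isomorphically onto its range.

For $\xi$ in that range with $|\xi|\le\sigma$, take the $e\in\mathcal E$ with $\Pi(\theta_0+e)=\xi$. Solve \eqref{eq_theta} with data $\theta_0+e$, whose $\cH^k$ norm is $O(\sigma)$. We claim that, for $M$ large and $\sigma$ small,
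\begin{equation}\label{eq_bootstrap}
\nm{\theta(\tau)}_k\le M\sigma e^{-\kappa\tau}\qquad\text{as long as}\qquad|\Pi\theta(\tau)|\le\sigma e^{-\kappa\tau} .
\end{equation}
Indeed, while both inequalities hold, Duhamel's formula for $(1-\Pi)\theta$ and \eqref{eq_nonlinear} give $\nm\theta_{k-1}\lesssim(\sigma+M^2\sigma^2)e^{-\kappa\tau}$. Proposition \ref{prop_energy} gives
\[
\frac d{d\tau}(\theta,\theta)_k\le-\kappa_0(\theta,\theta)_k+C\nm\theta_{k-1}^2 .
\]
Hence $\nm\theta_k\le C(\sigma+M^2\sigma^2)e^{-\kappa\tau}$. With $M=4C$ and $\sigma$ small this improves the assumed bound, which proves the claim.

At any time when the second inequality in \eqref{eq_bootstrap} is an equality, and has held up to then,
\[
\frac d{d\tau}\big(e^{2\kappa\tau}|\Pi\theta|^2\big)\ge\kappa\sigma^2-CM^2\sigma^3>0 .
\]
If such a time $\tau_*$ existed for every $\xi$, it would depend continuously on $\xi$, and $\xi\mapsto e^{\kappa\tau_*}\Pi\theta(\tau_*)$ would retract the ball $|\xi|\le\sigma$ onto its boundary. This contradicts Brouwer's theorem. So for some $\xi$, \eqref{eq_bootstrap} holds for all $\tau\ge0$, which is \eqref{eq_convergence}. The whole argument respects axisymmetry.

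The Sobolev embedding on rescaled shells gives
\begin{equation}\label{eq_pointwise}
|\grad^j\theta|+|\grad^j\bU\theta|\lesssim\sigma e^{-\kappa\tau}\jy^{3/4-j},\qquad j\le2 .
\end{equation}
Since $L^{\gamma-1}=T/(T-t)$, the gradient rates follow. On bounded sets $|\partial_t\rho|\lesssim L^{2\gamma-3/2}$. This is integrable in time, because $dt=-L^{-\gamma}dL$ and $\gamma>\frac12$. So $\rho$ has a locally uniform limit at time $T$.

It remains to prove \eqref{eq_cusp}. Consider a trajectory of $\bV+\bU\theta$ in $\partial\Omega\cap\{|y|\ge1\}$. By \eqref{eq_bounds} and \eqref{eq_pointwise}, it satisfies $\frac d{d\tau}\log|y|\gtrsim1$ and $\frac d{d\tau}\log|y|=1+O(|y|^{-1/4})$. So $e^{-\tau}|y|$ changes along it by a bounded factor. Also
\[
\frac d{d\tau}\log\frac{P+\theta}P=-\frac{\bU\theta\cdot\grad P}P=O(e^{-\kappa\tau}) .
\]
If $|x|$ is small and $L\le|x|$, the trajectory through $(x/L,0)$ crossed $|y|=1$ at a time $\tau_0\ge0$ with $e^{-\tau_0}\approx|x|$. At that time $(P+\theta)/P=1+O(e^{-\kappa\tau_0})$. Therefore
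\[
\rho(x,0,t)=L^\gamma P(x/L,0)\big(1+O(|x|^\kappa)\big),
\]
and \eqref{eq_cusp} follows as $L\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_smooth}]
Let $\mathcal D$ consist of the axisymmetric functions in $C_c^\infty(\overline\Omega)$, or of the polynomials in $|x|^2$ and $z$ times $e^{-|y|^2}$. Both spaces are dense in the axisymmetric part of $\cH^k$, the second because Hermite functions span a dense subspace of the Schwartz class. Choose a small $\theta_0$ with $P+\theta_0\in\mathcal D$, and let $\rho_0:=P+\theta_0+e\in\mathcal D$.

The finite energy solution with this data is smooth, rapidly decaying and axisymmetric while it exists. By uniqueness it coincides with the solution of Theorem \ref{thm_stable}. It remains smooth up to time $T$, since $\grad\rho$ and $\grad u$ are bounded on compact subintervals of $[0,T)$. The value $\rho(0,t)$ is constant in time and tends to zero, so $\rho_0(0)=0$. Finally, $x\cdot\grad_xP\gtrsim|x|^2$ on the boundary for $|x|\le1$. By \eqref{eq_pointwise} and axisymmetry, the same holds for $\rho_0$ when $\sigma$ is small.
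\end{proof}

We finish with the energy estimate. The point is that each derivative gains a fixed amount of damping from the outgoing flow, while the nonlocal term costs a constant independent of $k$.

\begin{proof}[Proof of Proposition \ref{prop_energy}]
Constants denoted by $C_0$ are independent of $k$. Let $\vartheta:=1/(2\sqrt n)$, and let $D^k\theta$ be the array of tensors $\vartheta^j\partial_z^j\grad_x^{k-j}\theta$, $0\le j\le k$, with its Euclidean norm. For a smooth radial weight $\ell\approx\jy$, to be chosen, put
\[
(\theta,\theta)_k:=\int_\Omega\big(\theta^2+\ell^{2k}|D^k\theta|^2\big)\,d\mu,\qquad d\mu:=\jy^{-\frac32-(n+1)}dy .
\]
By interpolation on each shell, this is equivalent to $\nm\theta_k^2$.

\emph{Step 1: the transport terms.} We apply $D^k$ to $\gamma\theta-\bV\cdot\grad\theta$, pair with $\ell^{2k}D^k\theta$ and integrate by parts. There is no boundary term, because $\bV$ is tangent to $\partial\Omega$. Terms with two or more derivatives on $\bV$ are at most $C\nm\theta_k[\theta]_k$, by \eqref{eq_bounds}.

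The terms with exactly one derivative on $\bV$ are a sum of $k$ contractions of $D^k\theta$ with $\grad\bV$. Their contribution to the integrand is at most $-k\lambda(y)\ell^{2k}|D^k\theta|^2$, where $\lambda$ is a bounded function independent of $k$. Since $\grad\bV(0)$ is diagonal with entries at least $\gamma/2$, we can take $\lambda\ge\gamma/4$ on some ball $|y|\le r_0$. Since $\grad\bV=\mathrm{Id}+O(\jy^{\gamma-1})$, we can also take $\lambda\ge1-C_0\jy^{\gamma-1}$. Altogether, the coefficient of $\ell^{2k}|D^k\theta|^2$ is at most
\begin{equation}\label{eq_coefficient}
k\big(\bV\cdot\grad\log\ell-\lambda\big)+\gamma-\tfrac34+C_0\jy^{\gamma-1} .
\end{equation}

\emph{Step 2: the nonlocal term.} Up to $C\nm\theta_k[\theta]_k$, the term $\bU\theta\cdot\grad P$ contributes at most $C_0\int w^2|D^ku||D^k\theta|\,dy$, where $u:=\bU\theta$ and $w^2dy:=\jy^{\gamma-1}\ell^{2k}d\mu$. Write $u=(u^x,u^z)$. Darcy's law gives $\partial_zu^z=-\div_xu^x$ and $\partial_zu^x=\grad_x(u^z+\theta)$. By the choice of $\vartheta$, the $j$th entry of $D^ku$ is therefore at most half the previous one, plus the previous entry of $D^k\theta$. Hence
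\[
|D^ku|\le C_0\big(|\grad_x^ku|+|D^k\theta|\big) .
\]
For a horizontal multi-index $\alpha$ with $\alpha_i\ge1$ we have $\partial^\alpha p=-\partial^{\alpha-e_i}u_i$. Testing $\partial^\alpha$ of Darcy's law with $w^2\partial^\alpha u$ gives
\[
\nm{w\,\partial^\alpha u}_{L^2}\le\nm{w\,\partial^\alpha\theta}_{L^2}+2\nm[\big]{|\grad w|\,\partial^{\alpha-e_i}u_i}_{L^2} .
\]
The last term is at most $C[\theta]_k$. So the nonlocal term only enlarges $C_0$ in \eqref{eq_coefficient}.

\emph{Step 3: the weight.} Prescribe $\chi:=y\cdot\grad\log\ell$ as a smooth function of $|y|$, with $\chi\le1$ everywhere, $\chi=0$ near the origin, $\chi\le0$ for $|y|\le r_0$, $\chi=-M_0$ for $r_0\le|y|\le r_1$, and $\chi=1$ for $|y|\ge2r_1$. Then $\bV\cdot\grad\log\ell=\chi\,y\cdot\bV/|y|^2$. Since $y\cdot\bV\gtrsim|y|^2$, we can fix $M_0$, independently of $k$ and $r_1$, so that
\[
\bV\cdot\grad\log\ell-\lambda\le-\gamma/4\quad\text{for }|y|\le r_1,\qquad
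\bV\cdot\grad\log\ell-\lambda\le C_0\jy^{\gamma-1}\quad\text{for }|y|\ge r_1 .
\]
Take $k\ge4C_0/\gamma$, and then take $r_1$ large depending on $k$. The expression \eqref{eq_coefficient} is then at most $-\frac12(\frac34-\gamma)$ everywhere.

At order zero, a direct integration by parts gives
\[
\int_\Omega\theta\,\cL\theta\,d\mu\le-(\tfrac34-\gamma)\int_\Omega\theta^2d\mu+C[\theta]_k^2 .
\]
Adding the two estimates and using Young's inequality proves \eqref{eq_dissipative}.

Finally, \eqref{eq_nonlinear} follows from Leibniz's rule and the Sobolev embedding on rescaled shells, since $|\bU\theta|\lesssim\nm\theta_k\jy^{3/4}$ grows less than linearly. The one term with $k+1$ derivatives of $\theta$ is integrated by parts, using that $\bU\theta$ is divergence free and tangent to $\partial\Omega$.
\end{proof}

\end{document}
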